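\documentclass[a4paper]{elsarticle}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Con}{\mathsf{Con}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Modular commutator theory embeds in semi-abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the congruence lattice of any algebra in a congruence modular variety embeds in the lattice of normal subalgebras of a loop with operators, in such a way that the modular commutator becomes the weighted commutator of Gran, Janelidze and Ursini, for every weight. In particular, every such congruence lattice is isomorphic to a lattice of permuting equivalence relations. We deduce that every identity of normal subgroup lattices holds in all congruence modular varieties, so that there is a largest modular congruence variety, namely that of groups. We also show that every congruence modular variety has exactly the same congruence identities as some semi-abelian variety. No finiteness assumption is made.

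\medskip
\noindent AMS Math. Subj. Class.: 08B10, 08A30, 06C05, 18E13, 20N05.
\end{abstract}

\maketitle

\section*{Introduction}

The normal subgroups of a group form a modular lattice, on which the commutator is a commutative operation distributing over joins. Modularity comes from the equality $XY=YX$, that is, from the permutability of congruences. Much of the resulting theory survives in varieties whose congruences do not permute, provided that their congruence lattices are modular. This article shows that this greater generality produces no new lattices and no new commutators, up to embedding. We first recall three lines of earlier work.

\subsection*{Lattices of permuting equivalence relations}
A lattice is \emph{linear}, or \emph{of type $1$}, if it is isomorphic to a lattice of pairwise permuting equivalence relations. B.~J\'onsson \cite{J53} showed that linear lattices satisfy the Arguesian identity, which is strictly stronger than the modular law. M.~Haiman \cite{Ha} found a sequence of higher Arguesian identities valid in linear lattices, and Arguesian lattices in which they fail.

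\subsection*{Modular congruence varieties}
The \emph{congruence variety} of a variety $\mathbb C$ of algebras is the variety of lattices generated by the congruence lattices $\Con(A)$ with $A$ in $\mathbb C$. Its identities are the \emph{congruence identities} of $\mathbb C$ (see \cite{J80}). R.~Freese and B.~J\'onsson \cite{FJ} discovered in 1976 that every modular congruence variety is Arguesian, and further identities of this kind were found in \cite{FHH}. Freese \cite{F94} proved that Haiman's lattices belong to no modular congruence variety, and Freese and P.~Lipparini \cite{FL} extended this to all proper congruence varieties. These results exclude particular non-linear lattices, and leave the question of whether congruence lattices in modular varieties are always linear. For locally finite varieties, D.~Hobby and R.~McKenzie \cite[Chapter 8]{HM} reduce modularity to permutability by restricting congruences to minimal sets, whose construction needs finiteness.

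A related question is whether there is a largest modular congruence variety. That of abelian groups was a candidate (see \cite{Cz}) until P.~P.~P\'alfy and Cs.~Szab\'o \cite{PS}, following the example of \cite{KP}, showed that the congruence variety of groups is strictly larger.

\subsection*{Modular and weighted commutators}
J.~D.~H.~Smith's commutator for Mal'tsev varieties \cite{S} extends to all congruence modular varieties \cite{FM}. In a semi-abelian variety it can be described through subalgebras. Given subalgebras $W,X,Y$ of $B$, M.~Gran, G.~Janelidze and A.~Ursini \cite{GJU} define the \emph{weighted commutator} $[X,Y]_{B\mid W}$ as the image in $B$ of the kernel of the canonical morphism
\begin{equation}\label{canonical}
W+X+Y\longrightarrow (W+X)\times_W(W+Y).
\end{equation}
The weight $W=0$ gives the Higgins commutator. For the weight $W=B$ they prove \cite[Corollary 7.2(d)]{GJU} that
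\begin{equation}\label{smith}
[E(0),E'(0)]_{B\mid B}=[E,E'](0)
\end{equation}
for all congruences $E,E'$ on $B$, where $E(0)$ is the $E$-class of $0$. A general modular variety has neither a zero nor a Mal'tsev term, so this description does not apply to it directly.

\medskip
We show that it applies after a change of algebra. By a \emph{loop with operators} we mean a loop $(B,\cdot,/,\backslash,0)$ equipped with further operations, each sending $(0,\dots,0)$ to $0$. Such an algebra generates a semi-abelian variety \cite{BJ}. Our main result (Theorem \ref{main}) is the following.

\medskip\noindent
\emph{For every algebra $A$ in a congruence modular variety there are a loop with operators $B$ and a lattice embedding $N$ of $\Con(A)$ in the lattice of normal subalgebras of $B$ such that $N([\alpha,\beta])=[N(\alpha),N(\beta)]_{B\mid W}$ for every weight $W$. In particular, $\Con(A)$ is linear.}

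\medskip\noindent
From this we obtain two results on congruence identities (Theorems \ref{groups} and \ref{same}).

\medskip\noindent
\emph{The congruence variety of groups is the largest modular congruence variety. Every modular congruence variety is the congruence variety of a semi-abelian variety.}

\medskip
The proof constructs a substitute for minimal sets in infinite algebras. Section \ref{rect} collects facts on compatible relations. In Section \ref{approx} we find polynomials that behave like a Mal'tsev operation on a given finite set, without collapsing a given abelian prime quotient of $\Con(A)$. Using the compactness arguments of Section \ref{compact}, we turn these polynomials into a loop in Section \ref{loops}. Section \ref{embedding} assembles the loops and recovers the commutator, and Section \ref{identities} treats congruence identities.

\section{Rectangular relations and the commutator}\label{rect}

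Throughout, $A$ is a non-empty algebra in a congruence modular variety $\mathbb C$, and $\Delta_A$ is its equality relation. For $\alpha,\beta\in\Con(A)$, let $M(\alpha,\beta)$ be the subalgebra of $A^4$ generated by the tuples $(a,a,a',a')$ with $a\mathrel\alpha a'$ and $(b,b',b,b')$ with $b\mathrel\beta b'$. The commutator $[\alpha,\beta]$ is the least congruence $\delta$ such that
\begin{equation}\label{tc}
x_1\mathrel\delta x_2\iff x_3\mathrel\delta x_4\qquad\text{for all }(x_1,x_2,x_3,x_4)\in M(\alpha,\beta).
\end{equation}
We use the following standard facts \cite[Chapters 4 and 5]{FM}.
\begin{itemize}
\item[(C1)] We have $[\alpha,\beta]=[\beta,\alpha]\le\alpha\wedge\beta$, the commutator distributes over arbitrary joins, and (\ref{tc}) holds for every congruence $\delta\ge[\alpha,\beta]$.
\item[(C2)] If $\pi$ is a surjective homomorphism with kernel congruence $\eta$, then $[\alpha,\beta]\vee\eta=\pi^{-1}[\pi(\alpha\vee\eta),\pi(\beta\vee\eta)]$.
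\item[(C3)] There is a term $d$ such that $d(x,x,y)=y$ holds in $\mathbb C$, and $d(a,b,b)\mathrel{[\alpha,\alpha]}a$ whenever $a\mathrel\alpha b$.
\end{itemize}
By (C3), a congruence $\alpha$ with $[\alpha,\alpha]=\Delta_A$ permutes with every congruence $\beta$. Indeed, $a\mathrel\alpha b\mathrel\beta c$ gives $a=d(a,b,b)\mathrel\beta d(a,b,c)\mathrel\alpha c$.

Let $\Theta$ be the set of completely meet irreducible congruences of $A$, and let $\theta^*$ be the unique upper cover of $\theta\in\Theta$. If $\alpha\not\le\beta$, there is $\theta\in\Theta$ with $\beta\le\theta$ and $\alpha\not\le\theta$, and then $\theta^*\le\alpha\vee\theta$. We call $\theta$ \emph{of abelian type} if $[\theta^*,\theta^*]\le\theta$, and \emph{prime} otherwise. Since $[\alpha\vee\theta,\beta\vee\theta]\le[\alpha,\beta]\vee\theta$, a prime $\theta$ satisfies
\begin{equation}\label{prime}
\alpha\not\le\theta\ \text{ and }\ \beta\not\le\theta\quad\Longrightarrow\quad[\alpha,\beta]\not\le\theta\ \text{ and }\ \alpha\wedge\beta\not\le\theta.
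\end{equation}

A relation on $A$ is \emph{admissible} if it is a subalgebra of some $A^n$, $n\ge1$, containing all constant tuples. Admissible relations are preserved by all polynomial operations. We regard the set $\cR$ of admissible relations as a relational language, and $A$ as an $\cR$-structure. A \emph{pp-formula} is an existentially quantified finite conjunction of atomic formulas, equalities included. The relation $\varphi^A$ defined in $A$ by a pp-formula $\varphi$ without parameters is again admissible.

\begin{definition}
A relation $R$ on a set is \emph{rectangular} if, for every partition of its coordinates into two blocks,
$$(\mathbf a,\mathbf b),\ (\mathbf a',\mathbf b),\ (\mathbf a',\mathbf b')\in R\quad\Longrightarrow\quad(\mathbf a,\mathbf b')\in R.$$
The least rectangular relation containing $R$ is denoted by $R^\sharp$.
\end{definition}

This is the parallelogram property of \cite{KS}.

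\begin{obs}\label{chain}{\rm
Let $R$ be admissible. For a fixed partition, the tuples $(\mathbf a,\mathbf b')$ arising as above form an admissible relation containing $R$. Applying this construction to all the partitions in cyclic succession gives a chain $R=R_0\subseteq R_1\subseteq\cdots$ with union $R^\sharp$. Hence $R^\sharp$ is admissible. A reflexive binary relation is rectangular exactly when it is an equivalence relation. So for binary $R$ the relation $R^\sharp$ is the congruence generated by $R$, and in particular $(\alpha\circ\beta)^\sharp=\alpha\vee\beta$.}
\end{obs}

Let $D(\alpha,\beta)$ be the set of tuples that are coordinatewise $[\alpha,\beta]$-related to a member of $M(\alpha,\beta)$. This admissible relation has the following properties.
\begin{itemize}
\item[(D1)] It contains $(a,a,a',a')$ for $a\mathrel\alpha a'$, and $(b,b',b,b')$ for $b\mathrel\beta b'$.
\item[(D2)] Its members satisfy $x_1\mathrel\alpha x_3$, $x_2\mathrel\alpha x_4$, $x_1\mathrel\beta x_2$ and $x_3\mathrel\beta x_4$.
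\item[(D3)] Its members satisfy $x_1\mathrel{[\alpha,\beta]}x_2\iff x_3\mathrel{[\alpha,\beta]}x_4$.
\item[(D4)] It is closed under changing any coordinate within its $[\alpha,\beta]$-class.
\end{itemize}

\begin{lemma}\label{closure}
Let $R\subseteq A^4$ be admissible, and put
$$S=\{(a,a')\mid(a,a,a',a')\in R\},\qquad T=\{(b,b')\mid(b,b',b,b')\in R\}.$$
If $\alpha\le S^\sharp$ and $\beta\le T^\sharp$, then $D(\alpha,\beta)\subseteq R^\sharp$.
\end{lemma}
\begin{proof}
The relation $\{(a,a')\mid(a,a,a',a')\in R^\sharp\}$ is rectangular and contains $S$, so it contains $\alpha$. The same argument applies to $T$ and $\beta$. Thus $R^\sharp$ contains $M(\alpha,\beta)$, and hence $P=M(\alpha,\beta)^\sharp$.

Write $w\mathrel\delta w'$ if $(\mathbf x,w),(\mathbf x,w')\in P$ for some $\mathbf x\in A^3$. The relation $\delta$ is admissible and symmetric. By rectangularity, $(\mathbf y,w)\in P$ and $w\mathrel\delta w'$ imply $(\mathbf y,w')\in P$. In particular $\delta$ is transitive, and so is a congruence. Like $M(\alpha,\beta)$, the relation $P$ is invariant under the coordinate permutations $(12)(34)$ and $(13)(24)$. Therefore $P$ is closed under changing any coordinate within its $\delta$-class.

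Let $(x_1,x_2,x_3,x_4)\in M(\alpha,\beta)$ with $x_1\mathrel\delta x_2$. Then $(x_1,x_1,x_3,x_4)\in P$. Also $(x_1,x_1,x_3,x_3)\in P$, because $x_1\mathrel\alpha x_3$. Hence $x_3\mathrel\delta x_4$. By symmetry (\ref{tc}) holds, so $[\alpha,\beta]\le\delta$ and $D(\alpha,\beta)\subseteq P$.
\end{proof}

\section{Approximate Mal'tsev operations}\label{approx}

In this section $\theta\in\Theta$ is of abelian type, $\mu=\theta^*$, and $\nu$ is the largest congruence with $[\nu,\mu]\le\theta$. Thus $\theta<\mu\le\nu$. A pair in $\mu\setminus\theta$ will be called \emph{critical}.

\begin{lemma}\label{collapse}
For every critical pair $(u,v)$ and finite set $F\subseteq A$ there is a unary polynomial $h$ such that $h(u)\mathrel\theta u$, $h(v)\mathrel\theta v$, and $h(F)$ lies in the $\nu$-class of $u$.
\end{lemma}
\begin{proof}
Polynomials of $A/\theta$ lift to $A$, so by (C2) we may assume $\theta=\Delta_A$. A polynomial fixing $u$ maps the $\nu$-class of $u$ into itself. By composing polynomials, it therefore suffices to show that for each $c$ outside this class the algebra
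$$T=\{(h(u),h(v),h(c))\mid h\text{ a unary polynomial}\}\le A^3$$
contains $(u,v,u)$.

The algebra $T$ contains $(u,v,c)$ and all constant triples. Let $\pi_i\colon T\to A$ be the projections, which are surjective, and let $\eta_i$ be their kernels. The first two coordinates of each element of $T$ are $\mu$-related, so $\pi_1^{-1}(\mu)=\pi_2^{-1}(\mu)$. Call this congruence $\mu'$. It is the least congruence strictly above $\eta_2$. The triples $(u,v,c)$ and $(u,u,u)$ show that $\eta_1\not\le\eta_2$, whence $\mu'\le\eta_1\vee\eta_2$.

Put $\kappa=\eta_1\wedge\eta_3$, and suppose that $\kappa\le\eta_2$. Then
$$[\eta_3,\mu']\le[\eta_3,\eta_1]\vee[\eta_3,\eta_2]\le\eta_2,$$
so $\pi_2(\eta_3\vee\eta_2)\le\nu$ by (C2). As $(u,v,c)\mathrel{\eta_3}(c,c,c)$, this gives $c\mathrel\nu v\mathrel\nu u$, a contradiction.

Hence $\mu'\le\kappa\vee\eta_2$. We have $\kappa\le\eta_1\le\mu'$, and $[\mu',\mu']\le\eta_2$ by (C2). Thus $[\kappa,\kappa]\le\kappa\wedge\eta_2=\Delta_T$, and $\kappa$ permutes with $\eta_2$. Consequently there is $\mathbf t\in T$ with $(u,u,u)\mathrel\kappa\mathbf t\mathrel{\eta_2}(v,v,v)$, and this means $\mathbf t=(u,v,u)$.
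\end{proof}

The next lemma produces, on a finite set, an approximate Mal'tsev operation in the sense of D.~Bourn and Z.~Janelidze \cite{BZ}. The point is that the approximation $f$ does not collapse the critical pair.

\begin{lemma}\label{malcev}
For every critical pair $(u,v)$ and finite set $F\subseteq A$ there are a unary polynomial $f$ and a ternary polynomial $t$ such that $(f(u),f(v))$ is critical, $f(F)$ lies in one $\nu$-class, and
$$t(x,y,y)=f(x),\qquad t(x,x,y)=f(y)\qquad\text{for all }x,y\in F.$$
\end{lemma}
\begin{proof}
We may assume $u,v\in F$. Let $K$ be the $\nu$-class of $u$, which is closed under $d$ because $d$ is idempotent. Consider the pairs $(f,t)$ of polynomials such that
\begin{itemize}
\item $(f(u),f(v))$ is critical;
\item $t(F^3)\subseteq K$, and $t(x,x,y)=f(y)$ for all $x,y\in F$.
\end{itemize}
These conditions imply $f(F)\subseteq K$. One such pair is $f=h$, $t(x,y,z)=d(h(x),h(y),h(z))$, with $h$ from Lemma \ref{collapse}. Call $(x,y)\in F^2$ \emph{good} if $t(x,y,y)=f(x)$. It suffices to make a given $(a,b)\in F^2$ good while keeping all good pairs good.

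Put $p=t(a,b,b)\in K$ and $g(z)=d(z,p,p)$, and define
$$f'=gf,\qquad t'(x,y,z)=d\bigl(t(x,y,z),\ p,\ d(f(x),t(x,y,y),p)\bigr).$$
Then $t'(F^3)\subseteq K$. If $(x,y)$ is good, the inner $d$ has value $p$, so $t'(x,y,z)=g(t(x,y,z))$. Hence good pairs stay good. Since every $(x,x)$ is good, we also get $t'(x,x,y)=f'(y)$. Moreover
$$t'(a,b,b)=d\bigl(p,p,d(f(a),p,p)\bigr)=f'(a).$$
Finally, let $x=f(u)$ and $y=f(v)$. Since $p\mathrel\nu y$ and $x\mathrel\mu y$, the tuple
$$(g(x),g(y),d(x,y,y),y)=d\bigl((x,y,x,y),(p,p,y,y),(p,p,y,y)\bigr)$$
lies in $M(\nu,\mu)$. By (C3), $d(x,y,y)\mathrel\theta x$, so its last two entries are not $\theta$-related. By (C1) neither are the first two. Thus $(f'(u),f'(v))$ is critical.
\end{proof}

We now pass to a limit in which these approximations become exact.

\begin{definition}
A \emph{regular sentence} has the form $\forall\mathbf x\,(\varphi(\mathbf x)\to\psi(\mathbf x))$, where $\varphi$ and $\psi$ are pp-formulas. A \emph{model} is a non-empty $\cR$-structure satisfying all regular sentences true in $A$.
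\end{definition}

We write $R^X$ for the interpretation of $R\in\cR$ in a model $X$. If a pp-formula defines $R$ in $A$, it defines $R^X$ in $X$. Thus $R\mapsto R^X$ preserves inclusions, finite intersections, composites, the equality relation and the total relation. Each $R^X$ contains the constant tuples, each congruence $\alpha$ gives an equivalence relation $\alpha^X$, rectangular relations remain rectangular, and (D1)--(D4) hold in $X$.

\begin{proposition}\label{limit}
There is a model $X$ such that:
\begin{itemize}
\item[(a)] $R^X=(R^\sharp)^X$ for every $R\in\cR$;
\item[(b)] $\nu^X=X\times X$;
\item[(c)] $\theta^X\ne\mu^X$.
\end{itemize}
\end{proposition}
\begin{proof}
Call the pairs $(R^\sharp,R)$, for $R\in\cR$, and the pair $(A^2,\nu)$ \emph{requirements}. We first show that for every requirement $(S,R)$, tuple $\mathbf s\in S$ and critical pair $(u,v)$, there is a unary polynomial $f$ with $f(\mathbf s)\in R$ and $(f(u),f(v))$ critical.

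For $(A^2,\nu)$ this is contained in Lemma \ref{malcev}. For $(R^\sharp,R)$ use the chain of Observation \ref{chain}. If $\mathbf s\in R_{k+1}$, then $\mathbf s=(\mathbf a,\mathbf b')$ with $(\mathbf a,\mathbf b),(\mathbf a',\mathbf b),(\mathbf a',\mathbf b')\in R_k$. Lemma \ref{malcev}, applied to the set of their entries, gives
$$f(\mathbf s)=t\bigl((\mathbf a,\mathbf b),(\mathbf a',\mathbf b),(\mathbf a',\mathbf b')\bigr)\in R_k$$
with $(f(u),f(v))$ critical. Repeating this with the new critical pair, we reach $R_0=R$. Since polynomials preserve admissible relations, any finite number of such demands can be met by one composite polynomial.

Conditions (a) and (b) say that $S^X\subseteq R^X$ for every requirement $(S,R)$. By the compactness theorem, it is enough to satisfy (c) together with finitely many requirements and finitely many regular sentences true in $A$. Fix these. Start with a critical pair $(u_0,v_0)$ and $F_0=\{u_0,v_0\}$. Given a finite set $F_i\subseteq A$ containing a critical pair $(u_i,v_i)$, choose:
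\begin{itemize}
\item a unary polynomial $f_i$ such that $(u_{i+1},v_{i+1})=(f_i(u_i),f_i(v_i))$ is critical and, for each fixed requirement $(S,R)$, all tuples of $S$ with entries in $F_i$ are sent into $R$;
\item a finite set $F_{i+1}\supseteq f_i(F_i)$ which, for each fixed sentence $\forall\mathbf x(\varphi\to\psi)$ and each $\mathbf a\in\varphi^A$ with entries in $F_i$, contains witnesses for the quantifiers of $\psi(f_i(\mathbf a))$.
\end{itemize}
The witnesses exist because $f_i(\mathbf a)\in\varphi^A\subseteq\psi^A$.

Let $X$ be the colimit of the sets $F_i$ along the maps $f_i$. For every $R\in\cR$, put a tuple in $R^X$ if it is represented at some stage by a tuple in $R$. It is then so represented at all later stages. A tuple satisfying a pp-formula $\varphi$ in $X$ is therefore represented at some stage by a tuple in $\varphi^A$. It follows that $X$ satisfies the fixed sentences, and it satisfies the fixed requirements by the choice of the $f_i$. Since every $(u_i,v_i)$ is critical, these pairs define an element of $\mu^X\setminus\theta^X$.
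\end{proof}

\section{Atomic compact structures}\label{compact}

This section concerns arbitrary relational structures. A structure $Y$ is \emph{atomic compact} \cite{We} if a system of atomic formulas with parameters in $Y$, in any set of unknowns, has a solution whenever all its finite subsystems do. Finite structures are atomic compact, and the property passes to products, retracts and reducts. A \emph{polymorphism} of $Y$ is a homomorphism $Y^n\to Y$. Recall that a pp-formula holds in a product exactly when it holds in every factor. It holds of a tuple in a retract of $Y$ exactly when it holds of that tuple in $Y$.

\begin{lemma}\label{extend}
Let $Y$ be atomic compact and non-empty, and let $Z$ be a structure in the same language. Let $(z_i)_{i\in I}$ and $(y_i)_{i\in I}$ be families in $Z$ and $Y$. Suppose that every pp-formula true of finitely many of the $z_i$ is true of the corresponding $y_i$. Then some homomorphism $Z\to Y$ sends each $z_i$ to $y_i$.
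\end{lemma}
\begin{proof}
Take an unknown $\xi_z$ for each $z\in Z$. Impose the atomic formulas true in $Z$ and the equations $\xi_{z_i}=y_i$. The solvability of a finite subsystem is a pp-condition on the $y_i$ that is satisfied by the $z_i$.
\end{proof}

The first part of the next proof adapts the classical argument that sufficiently saturated modules are pure-injective (see \cite{Pr}).

\begin{lemma}\label{saturated}
Let $\lambda$ be an infinite cardinal, and let $Y$ be a $\lambda^+$-saturated structure in a language of size at most $\lambda$. Suppose that all relations pp-definable in $Y$ without parameters are rectangular. Then $Y$ is atomic compact and has a Mal'tsev polymorphism, that is, one satisfying $m(x,y,y)=x=m(y,y,x)$.
\end{lemma}
\begin{proof}
Take a finitely solvable system and one of its unknowns $\xi$. For each finite subsystem, the values of $\xi$ in its solutions form a set $\varphi(Y,\mathbf b)$, where $\varphi$ is a pp-formula and $\mathbf b$ is a tuple of parameters. These sets have the finite intersection property. By rectangularity, $\varphi(Y,\mathbf b)$ and $\varphi(Y,\mathbf b')$ are equal or disjoint. So the family contains at most one set for each $\varphi$, and at most $\lambda$ sets in all. By saturation they have a common element, and substituting it for $\xi$ leaves the system finitely solvable. Transfinite induction over the unknowns gives a solution.

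Now apply Lemma \ref{extend} to $Z=Y^3$ and the assignments $(a,b,b)\mapsto a$ and $(c,c,e)\mapsto e$. Suppose that a pp-formula $\varphi(\mathbf x,\mathbf y)$ holds in $Y^3$, with triples of the first kind substituted for $\mathbf x$ and of the second kind for $\mathbf y$. Then $\varphi(\mathbf a,\mathbf c)$, $\varphi(\mathbf b,\mathbf c)$ and $\varphi(\mathbf b,\mathbf e)$ hold in $Y$. Rectangularity gives $\varphi(\mathbf a,\mathbf e)$, as required.
\end{proof}

The following fact goes back to W.~Taylor \cite{Ta}. We include a proof.

\begin{lemma}\label{core}
Every atomic compact structure $Y$ has a retract all of whose endomorphisms are automorphisms.
\end{lemma}
\begin{proof}
For an endomorphism $f$, let $\Gamma(f)$ be the set of pairs $(\varphi,\mathbf a)$ such that $\varphi$ is atomic and $\varphi(f(\mathbf a))$ holds in $Y$. By atomic compactness, the union of a chain of such sets is contained in another such set. Choose $f$ with $\Gamma(f)$ maximal, and give $U=f(Y)$ the induced structure. Every homomorphism $g\colon U\to Y$ satisfies $\Gamma(gf)=\Gamma(f)$, and is therefore an embedding.

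Suppose that some endomorphism of $U$ is not surjective. Then every copy of $U$ is a proper substructure of another copy. The union of a chain of copies of $U$ admits a homomorphism to $Y$, by atomic compactness, and hence one to $U$. This homomorphism is an embedding on each member of the chain, so it is an embedding. Thus the union is again a substructure of a copy of $U$. We can therefore build strictly increasing chains of copies of $U$ of every ordinal length, which is impossible for reasons of cardinality.

So all endomorphisms of $U$ are automorphisms, and $(f|_U)^{-1}f$ is a retraction of $Y$ onto $U$.
\end{proof}

\section{The loop at a meet irreducible congruence}\label{loops}

Let $\cL\subseteq\cR$ be the language consisting of the congruences $\alpha$ and the relations $D(\alpha,\beta)$. We attach to each $\theta\in\Theta$ a loop $U_\theta$ which is also an $\cL$-structure.

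\begin{theorem}\label{local}
Let $\theta\in\Theta$ be of abelian type. There is an atomic compact model $U=U_\theta$ such that $R^U=(R^\sharp)^U$ for all $R\in\cR$ and $\theta^U\ne(\theta^*)^U$. Moreover, $U$ carries a loop structure whose multiplication and divisions preserve the relations of $\cL$.
\end{theorem}
\begin{proof}
We use the notation of Section \ref{approx}. Put $\lambda=|\cR|+\aleph_0$, and let $Y$ be a $\lambda^+$-saturated elementary extension of the model of Proposition \ref{limit}. Then $Y$ is a model satisfying (a)--(c) of that proposition. By (a), its pp-definable relations are rectangular. By Lemma \ref{saturated}, $Y$ is atomic compact and has a Mal'tsev polymorphism $m$.

Choose $(u,v)\in\mu^Y\setminus\theta^Y$, and put
$$P=\{(x,y)\mid(u,v,x,y)\in M(\nu,\mu)^Y\}.$$
Then $(u,v)\in P$ and $P\subseteq\mu^Y$. Condition (\ref{tc}) for $M(\nu,\mu)$ and $\theta$ consists of regular sentences true in $A$, so $P$ is disjoint from $\theta^Y$.

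For $a,b\in Y$, the maps $x\mapsto m(x,a,b)$ and $x\mapsto m(b,a,x)$ are endomorphisms of $Y$, because all relations contain the constant tuples. They also preserve $P$. Indeed, (b) gives $(a,a,b,b)\in M(\nu,\mu)^Y$, and
$$m\bigl((u,v,x,y),(a,a,a,a),(a,a,b,b)\bigr)=(u,v,m(x,a,b),m(y,a,b)).$$
For the second map, reverse the order of the three tuples.

The expanded structure $(Y,P)$ is atomic compact, since $P$ is defined by an atomic formula with parameters. Let $U$ be its retract given by Lemma \ref{core}, with retraction $r$. Then $U$ is an atomic compact model satisfying (a), and $(r(u),r(v))\in P$ shows that $\theta^U\ne\mu^U$. The restriction $m'$ of $rm$ to $U^3$ is a Mal'tsev polymorphism of the $\cR$-structure $U$. Fix any element $0\in U$ and define
$$x\cdot y=m'(x,0,y).$$
This is a polymorphism with neutral element $0$. Its left and right translations are endomorphisms of $(U,P\cap U^2)$, and hence automorphisms. Thus $U$ is a loop.

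It remains to treat the divisions. We consider right division, the other case being symmetric. Suppose that $xy\mathrel{\alpha^U}x'y'$ and $y\mathrel{\alpha^U}y'$. Then $xy\mathrel{\alpha^U}x'y$. Since translation by $y$ is an automorphism, $x\mathrel{\alpha^U}x'$. So right division preserves every $\alpha^U$.

Write $D=D(\alpha,\beta)^U$ and $\delta=[\alpha,\beta]^U$, and suppose that $\mathbf q$ and the coordinatewise product $\mathbf p\mathbf q$ lie in $D$. We must show that $\mathbf p\in D$. By (D2) and the previous paragraph, $p_1\mathrel{\beta^U}p_2$ and $p_1\mathrel{\alpha^U}p_3$. By (D1), $D$ therefore contains
$$\mathbf p'=m'\bigl((p_1,p_2,p_1,p_2),(p_1,p_1,p_1,p_1),(p_1,p_1,p_3,p_3)\bigr)=(p_1,p_2,p_3,p_4'),$$
where $p_4'=m'(p_2,p_1,p_3)$. Put $w=p_4q_4$ and $w'=p_4'q_4$. Then $D$ contains
$$m'\bigl(\mathbf p\mathbf q,\ \mathbf p'\mathbf q,\ (w',w',w',w')\bigr)=(w',w',w',w).$$
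So $w'\mathrel\delta w$ by (D3). Dividing by $q_4$ gives $p_4'\mathrel\delta p_4$, and $\mathbf p\in D$ by (D4).
\end{proof}

\begin{definition}\label{two}
For prime $\theta\in\Theta$, let $U=U_\theta$ be the two-element group $\{0,1\}$. Let $\alpha^U$ be the equality relation if $\alpha\le\theta$, and the total relation otherwise. Let $D(\alpha,\beta)^U$ consist of all tuples satisfying the four conditions in (D2) for $\alpha^U$ and $\beta^U$.
\end{definition}

These relations are defined by equalities between coordinates, so every operation on $U$ is a polymorphism. Properties (D1) and (D2) are clear. Properties (D3) and (D4) hold because, by (\ref{prime}), $[\alpha,\beta]^U$ is total exactly when $\alpha^U$ and $\beta^U$ both are.

\begin{lemma}\label{cut}
Let $\theta$ be prime, and let $\varphi$ be a pp-formula of $\cL$ true of $(e_1,\dots,e_n)$ in $U_\theta$. Then there is a pair $(a_0,a_1)\in A^2\setminus\theta$ such that $\varphi(a_{e_1},\dots,a_{e_n})$ holds in $A$.
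\end{lemma}
\begin{proof}
List the congruences occurring in $\varphi$, together with $\alpha$, $\beta$ and $[\alpha,\beta]$ for each $D(\alpha,\beta)$ occurring in $\varphi$. Let $\gamma$ be the meet of the listed congruences that are not below $\theta$. By (\ref{prime}) we can choose $(a_0,a_1)\in\gamma\setminus\theta$.

It suffices to check that $i\mapsto a_i$ preserves the relations occurring in $\varphi$. For congruences this is clear. For $D(\alpha,\beta)$ it follows from (D1) if $\alpha\le\theta$ or $\beta\le\theta$. Otherwise $\gamma\le[\alpha,\beta]$, and then $\{a_0,a_1\}^4\subseteq D(\alpha,\beta)$ by (D4).
\end{proof}

\begin{corollary}\label{hom}
For every $\theta\in\Theta$, with $U=U_\theta$, the map $\alpha\mapsto\alpha^U$ is a homomorphism of bounded lattices from $\Con(A)$ to the congruence lattice of the loop $U$. Moreover, $\alpha^U\subseteq\theta^U$ implies $\alpha\le\theta$.
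\end{corollary}
\begin{proof}
For prime $\theta$ this follows from (\ref{prime}). Let $\theta$ be of abelian type. Meets and bounds are preserved because $U$ is a model. Joins are preserved because
$$(\alpha\vee\beta)^U=((\alpha\circ\beta)^\sharp)^U=(\alpha\circ\beta)^U=\alpha^U\circ\beta^U.$$
If $\alpha^U\subseteq\theta^U$ and $\alpha\not\le\theta$, then $(\theta^*)^U\subseteq(\alpha\vee\theta)^U=\theta^U$, contrary to Theorem \ref{local}.
\end{proof}

\section{The embedding theorem}\label{embedding}

Corollary \ref{hom} already embeds $\Con(A)$ in the congruence lattice of a product of loops. To recover the commutator we add operations that mix the factors.

\begin{theorem}\label{main}
Let $A$ be an algebra in a congruence modular variety. There are a loop with operators $B$ and an embedding of bounded lattices $\Con(A)\to\Con(B)$, $\alpha\mapsto\alpha^B$, such that for all $\alpha,\beta\in\Con(A)$:
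\begin{itemize}
\item[(a)] $[\alpha,\beta]^B=[\alpha^B,\beta^B]$;
\item[(b)] the normal subalgebras $N(\alpha)=\alpha^B(0)$ satisfy
$$N([\alpha,\beta])=[N(\alpha),N(\beta)]_{B\mid W}$$
for every subalgebra $W$ of $B$, where the weighted commutator is taken in the semi-abelian variety generated by $B$.
\end{itemize}
\end{theorem}
\begin{proof}
Form the product, both of loops and of $\cL$-structures,
$$B=\prod_{\theta\in\Theta}U_\theta^{\,U_\theta}.$$
It is atomic compact and satisfies (D1)--(D4). As its operations take all polymorphisms of this $\cL$-structure that send $(0,\dots,0)$ to $0$. They include the loop operations. Each $\alpha^B$ is a congruence of $B$. Intersections and composites of product relations are computed factorwise, so Corollary \ref{hom} shows that $\alpha\mapsto\alpha^B$ is a homomorphism of bounded lattices. If $\alpha\not\le\beta$, choose $\theta\in\Theta$ above $\beta$ and not above $\alpha$. Then $\alpha^{U_\theta}\not\subseteq\beta^{U_\theta}$ by the same corollary. So the homomorphism is injective.

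Fix $\alpha$ and $\beta$. The subalgebra $D(\alpha,\beta)^B$ of $B^4$ contains $M(\alpha^B,\beta^B)$ by (D1). Hence (D3) gives
\begin{equation}\label{upper}
[\alpha^B,\beta^B]\le[\alpha,\beta]^B.
\end{equation}

For the converse, choose $a\in N(\alpha)$ such that, for each $\theta$, the coordinates of $a$ in the copies of $U_\theta$ run through the whole class $\alpha^{U_\theta}(0)$. Choose $b\in N(\beta)$ similarly, and let $c\in N([\alpha,\beta])$ be arbitrary. We claim that $B$ has a binary polymorphism $t$ with
\begin{equation}\label{values}
t(0,0)=t(0,b)=t(a,0)=0,\qquad t(a,b)=c.
\end{equation}
Apply Lemma \ref{extend} to the elements $(0,0),(0,b),(a,0),(a,b)$ of $B^2$. We have to show that if $\varphi$ is a pp-formula of $\cL$ such that $\varphi(0,0,a,a)$ and $\varphi(0,b,0,b)$ hold in $B$, then $\varphi(0,0,0,c)$ holds in $B$. Put $R=\varphi^A$, and define $S$ and $T$ as in Lemma \ref{closure}.

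We first prove that $\alpha\le S^\sharp$. Otherwise there is $\theta\in\Theta$ with $S\subseteq\theta$ and $\alpha\not\le\theta$. By the choice of $a$, the formula $\varphi(0,0,x,x)$ holds in $U=U_\theta$ for every $x\in\alpha^U(0)$. There are two cases.
\begin{itemize}
\item Let $\theta$ be of abelian type. The regular sentence $\forall x,y\,(\varphi(y,y,x,x)\to y\mathrel\theta x)$ is true in $A$, hence in $U$. So $\alpha^U(0)\subseteq\theta^U(0)$. For loop congruences this implies $\alpha^U\subseteq\theta^U$, contrary to Corollary \ref{hom}.
\item Let $\theta$ be prime. Then $\varphi(0,0,1,1)$ holds in $U$, and Lemma \ref{cut} gives a pair in $S\setminus\theta$, again a contradiction.
\end{itemize}
In the same way $\beta\le T^\sharp$. Lemma \ref{closure} now gives $D(\alpha,\beta)\subseteq R^\sharp$.

Next, let $c'$ be a coordinate of $c$, lying in $U=U_\theta$ say, so that $c'\in[\alpha,\beta]^U(0)$. We check $\varphi(0,0,0,c')$ in $U$. If $\theta$ is of abelian type, then by (D4)
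$$(0,0,0,c')\in D(\alpha,\beta)^U\subseteq(R^\sharp)^U=R^U,$$
and $R^U$ is defined by $\varphi$. Let $\theta$ be prime. If $c'=0$, the tuple is constant and so satisfies $\varphi$. If $c'=1$, then neither $\alpha$ nor $\beta$ is below $\theta$, so $\varphi(0,0,1,1)$ and $\varphi(0,1,0,1)$ hold in $U$. Applying the polymorphism $\min$ gives $\varphi(0,0,0,1)$. This proves the claim.

By (\ref{values}), $t$ is an operation of $B$. Put
$$t_1(x,y)=t(x,y)/t(x,0),\qquad t_2(x,y)=t_1(x,y)/t_1(0,y).$$
Then $t_2(a,b)=c$, and $t_2(x,0)=0=t_2(0,y)$ are identities of $B$. Evaluate $t_2$ in the coproduct $W+N(\alpha)+N(\beta)$, taking $a$ from the second summand and $b$ from the third. By these identities the result lies in the kernel of (\ref{canonical}), and its image in $B$ is $c$. As $c$ was arbitrary, we obtain the first inclusion in
\begin{align*}
N([\alpha,\beta])&\subseteq[N(\alpha),N(\beta)]_{B\mid W}\subseteq[N(\alpha),N(\beta)]_{B\mid B}\\
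&=[\alpha^B,\beta^B](0)\subseteq N([\alpha,\beta]).
\end{align*}
The other steps are the naturality of (\ref{canonical}) in $W$, then (\ref{smith}), and then (\ref{upper}). This proves (b). It also proves (a), since a congruence of a loop is determined by the class of $0$.
\end{proof}

\begin{corollary}\label{linear}
The congruence lattice of any algebra in a congruence modular variety embeds in the lattice of normal subloops of a loop. In particular it is linear, and it satisfies all of Haiman's higher Arguesian identities.
\end{corollary}

Semi-abelian varieties are congruence modular, and universal sentences pass to substructures. Together with (\ref{smith}), this gives:

\begin{corollary}\label{transfer}
For a universal first-order sentence in the language of bounded lattices with a binary operation $[-,-]$, the following conditions are equivalent:
\begin{itemize}
\item[(a)] it holds for the congruences of every algebra in every congruence modular variety, with the modular commutator;
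\item[(b)] it holds for the normal subalgebras of every algebra $B$ in every semi-abelian variety, with the weighted commutator $[-,-]_{B\mid B}$.
\end{itemize}
\end{corollary}

\section{Congruence identities}\label{identities}

Lattice identities can be transferred along maps that are not homomorphisms. The following lemma isolates the idea behind the algorithm of Pixley \cite{Pi} and Wille \cite{Wi}.

\begin{lemma}\label{retract}
Let $\gamma_1,\dots,\gamma_n$ be equivalence relations on a set $C$, and $\tilde\gamma_1,\dots,\tilde\gamma_n$ equivalence relations on a set $F$. Let $I\subseteq F$ be a union of $\tilde\gamma_i$-classes for each $i$. Suppose that $j\colon C\to I$ and $r\colon I\to C$ satisfy $rj=1_C$, $j(\gamma_i)\subseteq\tilde\gamma_i$ and $r(\tilde\gamma_i\cap I^2)\subseteq\gamma_i$. Then, for lattice terms $p$ and $q$, the inclusion $p(\tilde\gamma)\subseteq q(\tilde\gamma)$ implies $p(\gamma)\subseteq q(\gamma)$.
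\end{lemma}
\begin{proof}
By induction on a lattice term $s$, the set $I$ is a union of $s(\tilde\gamma)$-classes, $j(s(\gamma))\subseteq s(\tilde\gamma)$, and $r(s(\tilde\gamma)\cap I^2)\subseteq s(\gamma)$. For joins, note that a chain of related elements starting in $I$ stays in $I$. Hence $p(\gamma)=rj(p(\gamma))\subseteq r(q(\tilde\gamma)\cap I^2)\subseteq q(\gamma)$.
\end{proof}

The next lemma is known. Its terms are the Catalan terms of Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlstr\"om \cite{BGJLW}. The idea of retracting a free group onto a Mal'tsev algebra goes back to O.~V.~Sipacheva \cite{Si}. We give a short proof.

\begin{lemma}\label{catalan}
A variety with a Mal'tsev term $m$ has terms $\psi_n(x_0,\dots,x_{2n})$, $n\ge0$, such that $\psi_0(x)=x$ and
$$\psi_n(x_0,\dots,x_{2n})=\psi_{n-1}(x_0,\dots,x_{i-1},x_{i+2},\dots,x_{2n})\quad\text{whenever }x_i=x_{i+1}.$$
\end{lemma}
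\begin{proof}
Suppose that the terms up to $\psi_{n-1}$ are defined, and let $a_i(\mathbf x)$ be the right-hand side above, for $0\le i<2n$. If $x_i=x_{i+1}$ and $x_k=x_{k+1}$, then $a_i(\mathbf x)=a_k(\mathbf x)$. Indeed, for $|i-k|\le1$ the arguments of $\psi_{n-1}$ coincide, and otherwise both sides reduce to the same value of $\psi_{n-2}$. Define
$$t_0=a_0,\qquad t_i(\mathbf x)=m\bigl(t_{i-1}(\mathbf x),\,t_{i-1}(\mathbf x'),\,a_i(\mathbf x)\bigr),$$
where $\mathbf x'$ is $\mathbf x$ with $x_{i+1}$ replaced by $x_i$.

We show by induction on $i$ that $t_i(\mathbf x)=a_k(\mathbf x)$ whenever $k\le i$ and $x_k=x_{k+1}$. For $k=i$ this holds because $\mathbf x'=\mathbf x$. For $k<i$ we have $x'_k=x'_{k+1}$ and $x'_i=x'_{i+1}$, so
$$t_{i-1}(\mathbf x')=a_k(\mathbf x')=a_i(\mathbf x')=a_i(\mathbf x).$$
Hence $t_i(\mathbf x)=t_{i-1}(\mathbf x)=a_k(\mathbf x)$. Take $\psi_n=t_{2n-1}$.
\end{proof}

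\begin{theorem}\label{groups}
For a lattice identity, the following conditions are equivalent:
\begin{itemize}
\item[(a)] it holds in the lattice of normal subgroups of every group;
\item[(b)] it is a congruence identity of every congruence modular variety.
\end{itemize}
Thus the congruence variety of groups is the largest modular congruence variety.
\end{theorem}
\begin{proof}
Groups are congruence modular, so (b) implies (a). Assume (a). By Corollary \ref{linear}, it suffices to prove the identity in $\Con(C)$ for a loop $C$. Loops have a Mal'tsev term, so Lemma \ref{catalan} applies.

In the free group on the set $C$, let $I$ be the set of alternating products $x_0x_1^{-1}x_2\cdots x_{2n-1}^{-1}x_{2n}$ with $x_i\in C$ and $n\ge0$. It is closed under $xy^{-1}z$. So, for a fixed generator $e\in C$, it is a group under $x*y=xe^{-1}y$. Let $j\colon C\to I$ be the inclusion, and put
$$r(x_0x_1^{-1}\cdots x_{2n})=\psi_n(x_0,\dots,x_{2n}).$$
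A step of free reduction deletes two adjacent equal letters and leaves an alternating word. Hence $r$ is well defined, and $rj=1_C$.

For $\gamma\in\Con(C)$, let $\tilde\gamma$ relate two elements of $I$ if they have the same image in the free group on the set $C/\gamma$. This is a congruence of the group $(I,*)$, and $j(\gamma)\subseteq\tilde\gamma$. The map $r$ is defined for the loop $C/\gamma$ by the same terms, so $r(\tilde\gamma)\subseteq\gamma$. The identity holds in $\Con(I,*)$ by (a), and Lemma \ref{retract}, with $F=I$, transfers it to $\Con(C)$.
\end{proof}

We finally treat each modular variety separately.

\begin{definition}
Let $\mathbb C^+$ be the variety of loops equipped with an $n$-ary operation $\hat t$ for each idempotent $n$-ary term $t$ of $\mathbb C$, $n\ge1$, subject to $\hat t(x,\dots,x)=x$ and to
$$\hat s(x_{i_1},\dots,x_{i_k})=\hat t(x_{j_1},\dots,x_{j_n})$$
whenever $s(x_{i_1},\dots,x_{i_k})=t(x_{j_1},\dots,x_{j_n})$ is an identity of $\mathbb C$.
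\end{definition}

The members of $\mathbb C^+$ are loops with operators, so $\mathbb C^+$ is semi-abelian.

\begin{theorem}\label{same}
A congruence modular variety $\mathbb C$ and the semi-abelian variety $\mathbb C^+$ have the same congruence identities. In particular, every modular congruence variety is the congruence variety of a Mal'tsev variety.
\end{theorem}
\begin{proof}
If $\mathbb C$ is trivial then so is $\mathbb C^+$, so assume it is not. Write $F(X)\supseteq X$ for the free algebra of $\mathbb C$ on a set $X$.

Let $C\in\mathbb C^+$. Let $I\subseteq F(C)$ consist of the elements $t(\mathbf c)$ with $t$ idempotent and $\mathbf c$ a tuple of generators. Equivalently, $I$ is the preimage of the generator under $F(C)\to F(\{*\})$. The axioms of $\mathbb C^+$ make $r(t(\mathbf c))=\hat t(\mathbf c)$ a well-defined retraction of $I$ onto $C$. For $\gamma\in\Con(C)$, let $\tilde\gamma$ be the kernel congruence of $F(C)\to F(C/\gamma)$. Then $\gamma\subseteq\tilde\gamma$, and $I$ is a union of $\tilde\gamma$-classes. Also $r(\tilde\gamma\cap I^2)\subseteq\gamma$, since $C/\gamma\in\mathbb C^+$. By Lemma \ref{retract}, every congruence identity of $\mathbb C$ holds in $\Con(C)$.

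Conversely, let $A\in\mathbb C$. It suffices to expand each loop $U=U_\theta$ to a member of $\mathbb C^+$ on which every $\alpha^U$ is a congruence. For then Corollary \ref{hom} embeds $\Con(A)$ in the congruence lattice of $\prod_\theta U_\theta\in\mathbb C^+$. Any map $\rho\colon F(U)\to U$ which is the identity on $U$ yields operations $\hat t(\mathbf x)=\rho(t(\mathbf x))$ satisfying the axioms of $\mathbb C^+$. If $\theta$ is prime, these operations preserve the $\alpha^U$ for any choice of $\rho$.

Let $\theta$ be of abelian type. Make $F(U)$ an $\cR$-structure by interpreting each $n$-ary $R$ as the subalgebra of $F(U)^n$ generated by $R^U$. If $\rho$ is a homomorphism of $\cR$-structures, then all the $\hat t$ preserve the $\alpha^U$. To find such a $\rho$ by Lemma \ref{extend}, we show that a pp-formula $\psi$ true in $F(U)$ of a tuple $\mathbf u$ from $U$ is true of $\mathbf u$ in $U$.

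Choose witnesses for $\psi(\mathbf u)$. Each relational conjunct then holds because a certain tuple is the value of a term on finitely many tuples from some $R^U$. Let $\mathbf w$ list, without repetition, the elements of $U$ occurring in these tuples, in $\mathbf u$ and in the witnesses. Let $\varphi(\mathbf w)$ be the conjunction of the finitely many memberships in relations $R^U$ just used, and regard $\psi$ as a formula in the same variables. If $\varphi(\mathbf a)$ holds in $A$, then a homomorphism of algebras $F(U)\to A$ sending $\mathbf w$ to $\mathbf a$ carries our witnesses to witnesses for $\psi(\mathbf a)$. So $\forall\mathbf x(\varphi\to\psi)$ is true in $A$, and hence in the model $U$. Therefore $\psi(\mathbf u)$ holds in $U$.
\end{proof}

We close by noting some limits of these results.

\begin{remark}
(a) The embedding of Theorem \ref{main} cannot always be chosen to be an isomorphism. By \cite{RTW}, the congruence lattice of the free bounded lattice on $\aleph_2$ generators is not isomorphic to the congruence lattice of any algebra with permuting congruences.

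\noindent(b) In Theorem \ref{groups}, groups cannot be replaced by abelian groups, by \cite{PS}.

\noindent(c) Theorem \ref{groups} concerns identities, and does not assert that $\Con(A)$ embeds in a lattice of normal subgroups. The following example shows that such an embedding cannot in general preserve the commutator.
\end{remark}

\begin{example}
Let $A$ be the non-associative algebra over a field with basis $a,b,c,p,q$, in which $ab=p$, $pc=q$, and all other products of basis elements are $0$. The commutator of two ideals $J,K$ is the ideal generated by $JK+KJ$. For the ideals $X,Y,Z$ generated by $a,b,c$ respectively, we have $[X,Y]=\langle p,q\rangle$ and $[Y,Z]=[Z,X]=\langle q\rangle$. Hence
$$[[X,Y],Z]=\langle q\rangle,\qquad[[Y,Z],X]=[[Z,X],Y]=0.$$
The three subgroups lemma excludes this configuration among the normal subgroups of a group.
\end{example}

\begin{thebibliography}{99}
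\bibitem{BJ} D. Bourn, G. Janelidze, Characterization of protomodular varieties of universal algebras, Theory Appl. Categ. 11 (2003) 143--147.
\bibitem{BZ} D. Bourn, Z. Janelidze, Approximate Mal'tsev operations, Theory Appl. Categ. 21 (2008) 152--171.
\bibitem{BGJLW} J. Brakensiek, V. Guruswami, B. M. P. Jansen, V. Lagerkvist, M. Wahlstr\"om, The richness of CSP non-redundancy, arXiv:2507.07942.
\bibitem{Cz} G. Cz\'edli, The congruence variety of metaabelian groups is not self-dual, Acta Math. Univ. Comenianae 63 (1994) 155--159.
\bibitem{F94} R. Freese, Finitely based modular congruence varieties are distributive, Algebra Universalis 32 (1994) 104--114.
\bibitem{FHH} R. Freese, C. Herrmann, A. P. Huhn, On some identities valid in modular congruence varieties, Algebra Universalis 12 (1981) 322--334.
\bibitem{FJ} R. Freese, B. J\'onsson, Congruence modularity implies the Arguesian identity, Algebra Universalis 6 (1976) 225--228.
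\bibitem{FL} R. Freese, P. Lipparini, Finitely based congruence varieties, Algebra Universalis 85 (2024), Paper No. 11.
\bibitem{FM} R. Freese, R. McKenzie, Commutator Theory for Congruence Modular Varieties, London Math. Soc. Lecture Note Ser. 125, Cambridge University Press, 1987.
\bibitem{GJU} M. Gran, G. Janelidze, A. Ursini, Weighted commutators in semi-abelian categories, J. Algebra 397 (2014) 643--665; arXiv:1510.04497.
\bibitem{Ha} M. D. Haiman, Arguesian lattices which are not type-1, Algebra Universalis 28 (1991) 128--137.
\bibitem{HM} D. Hobby, R. McKenzie, The Structure of Finite Algebras, Contemp. Math. 76, Amer. Math. Soc., 1988.
\bibitem{J53} B. J\'onsson, On the representation of lattices, Math. Scand. 1 (1953) 193--206.
\bibitem{J80} B. J\'onsson, Congruence varieties, Algebra Universalis 10 (1980) 355--394.
\bibitem{KS} K. A. Kearnes, \'A. Szendrei, Clones of algebras with parallelogram terms, Internat. J. Algebra Comput. 22 (2012) 1250005.
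\bibitem{KP} E. W. Kiss, P. P. P\'alfy, A lattice of normal subgroups that is not embeddable into the subgroup lattice of an abelian group, Math. Scand. 83 (1998) 169--176.
\bibitem{PS} P. P. P\'alfy, Cs. Szab\'o, An identity for subgroup lattices of abelian groups, Algebra Universalis 33 (1995) 191--195.
\bibitem{Pi} A. F. Pixley, Local Malcev conditions, Canad. Math. Bull. 15 (1972) 559--568.
\bibitem{Pr} M. Prest, Model Theory and Modules, London Math. Soc. Lecture Note Ser. 130, Cambridge University Press, 1988.
\bibitem{RTW} P. R\r{u}\v{z}i\v{c}ka, J. T\r{u}ma, F. Wehrung, Distributive congruence lattices of congruence-permutable algebras, J. Algebra 311 (2007) 96--116.
\bibitem{Si} O. V. Sipacheva, Compacta with a continuous Mal'tsev operation and retracts of topological groups, Moscow Univ. Math. Bull. 46 (1991) 22--24.
\bibitem{S} J. D. H. Smith, Mal'cev Varieties, Lecture Notes in Math. 554, Springer, 1976.
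\bibitem{Ta} W. Taylor, Some constructions of compact algebras, Ann. Math. Logic 3 (1971) 395--437.
\bibitem{We} B. W\c{e}glorz, Equationally compact algebras I, Fund. Math. 59 (1966) 289--298.
\bibitem{Wi} R. Wille, Kongruenzklassengeometrien, Lecture Notes in Math. 113, Springer, 1970.
\end{thebibliography}

\end{document}
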